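\documentclass[11pt,leqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{blank}[equation]{}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Orb}{\mathbb O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
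\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Aq}{A_{\fq}}
\newcommand{\s}[1]{\langle #1\rangle}

\begin{document}

\title[Non-vanishing of derived functor modules]{Non-vanishing of derived functor modules in the weakly fair range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fq=\fl\oplus\fu$ be a $\theta$-stable parabolic subalgebra for a connected real semisimple group. In the weakly fair range, Zuckerman's module $\Aq(\lambda)$ is unitary, but it may be zero. Kobayashi has asked for a necessary and sufficient condition for it not to vanish.

We give such a condition for every group, every $\fq$, and every integral weakly fair $\lambda$. Let $s_\lambda$ be a sum of root vectors for the simple roots of the subsystem orthogonal to $\lambda+\rho$. Then $\Aq(\lambda)\neq0$ if and only if $s_\lambda$ is a limit of $Q$-conjugates of elements of $\fu\cap\fp$. For linear groups with a compact Cartan subgroup, this covers the whole weakly fair range.

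The main step is a positivity theorem for the Joseph polynomials of orbital varieties, evaluated at weights which need not be dominant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The non-vanishing problem}

Let $G_\R$ be a connected semisimple Lie group with finite center, and let $\fg=\fk\oplus\fp$ be a complexified Cartan decomposition. Cohomological induction attaches a Harish-Chandra module $\Aq(\lambda)$ to a $\theta$-stable parabolic subalgebra $\fq=\fl\oplus\fu$ and a unitary character $\lambda$ of the real Levi subgroup. These modules quantize the elliptic coadjoint orbits.

Vogan \cite{Vogan84} proved that $\Aq(\lambda)$ is unitarizable whenever $\lambda$ is \emph{weakly fair}, that is, whenever $\lambda+\rho(\fu)$ is dominant. The module is guaranteed to be nonzero in the smaller \emph{good} range, where the infinitesimal character $\lambda+\rho$ is regular and dominant. Between the two ranges it is sometimes zero. These intermediate parameters occur in the discrete series of symmetric spaces \cite{OM84,Matsuki88} and in Arthur packets \cite{MR}, and in both settings one has to know which members of a list of modules $\Aq(\lambda)$ are actually present. The last problem in Section~3 of Kobayashi's survey \cite{Kobayashi22} asks for a necessary and sufficient condition for non-vanishing outside the good range.

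When $\fq$ is a Borel subalgebra containing a compact Cartan subalgebra, the weakly fair modules are the discrete series and their limits. The answer is then classical: the module is zero exactly when $\lambda+\rho$ is orthogonal to a compact simple root \cite{KZ}. For larger $\fq$, the weight $\lambda+\rho$ can leave the dominant chamber, and the known answers concern particular groups. Kobayashi \cite{Kobayashi92} treated the modules attached to indefinite Stiefel manifolds. Trapa \cite{Trapa01} solved the problem for $U(p,q)$ by an algorithm on Young tableaux. Du \cite{Du} simplified Trapa's condition, and Huang \cite{Huang} recast it as a system of linear inequalities matching the one known for $p$-adic groups; see also Deng, Huang, Xu and Zhao \cite{DHXZ}. For a general group one can test a given parameter by computing an alternating sum of characters. We know of no earlier uniform description of the parameters for which this sum cancels.

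\subsection{Aims of this paper}

We give a geometric criterion which is the same for all real forms of all types, and whose proof uses no classification.

Two restrictions should be stated at the outset. We work in the weakly fair range and say nothing beyond it. Moreover, while we prove that our condition is necessary for every weakly fair $\lambda$, we prove that it is sufficient when $\lambda$ is integral. Integrality is automatic if $G_\R$ is linear and has a compact Cartan subgroup. For those groups the problem is therefore settled throughout the weakly fair range.

\subsection{The criterion}

Choose a Cartan subalgebra of $\fl$ and a positive system containing the roots of $\fu$. The roots orthogonal to $\lambda+\rho$ form a root system, all of whose positive roots are roots of $\fu$. Let $\Pi_\lambda$ be its set of simple roots. With $X_\gamma$ a nonzero root vector for $\gamma$, put
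\[
s_\lambda=\sum_{\gamma\in\Pi_\lambda}X_\gamma,
\qquad
\fu_+=\bigoplus_{\alpha\in\Delta(\fu),\ \s{\lambda+\rho,\alpha}>0}\fg_\alpha .
\]
Let $Q$ be the complex parabolic subgroup with Lie algebra $\fq$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $\lambda$ be weakly fair and integral. The following conditions are equivalent:
\begin{enumerate}[(1)]
\item $\Aq(\lambda)\neq0$;
\item $s_\lambda$ lies in the closure of $\Ad(Q)(\fu\cap\fp)$;
\item some element of $s_\lambda+\fu_+$ is $Q$-conjugate to an element of $\fu\cap\fp$.
\end{enumerate}
\end{theorem}

Thus $\lambda$ enters only through its singular roots, and the real form enters only through the variety
\[
V_\fq=\overline{\Ad(Q)(\fu\cap\fp)}\subset\fu .
\]
One equation of $V_\fq$ that fails at $s_\lambda$ proves that the module is zero. One conjugation as in (3) proves that it is nonzero.

\subsection{Joseph polynomials}

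The variety $V_\fq$ is the closure of an orbital variety. Known results on associated cycles and Springer fibers imply that $\Aq(\lambda)\ne0$ if and only if the Joseph polynomial of $V_\fq$ does not vanish at $\lambda+\rho$. This polynomial is a sum of products of positive roots. At a non-dominant weight the terms can have both signs, and the difficulty is to rule out accidental cancellation.

\begin{theorem}[Theorem~\ref{thm:positivity}]
Let $V\subset\fu$ be the closure of an orbital variety, and let $\lambda$ be weakly fair and integral. The value at $\lambda+\rho$ of the Joseph polynomial of $V$ is positive if $s_\lambda\in V$, and zero otherwise.
\end{theorem}

To prove this, we restrict the equivariant class of $V$ to the affine space $s_\lambda+\fu_+$, on which all weights are positive. We show that $V$ meets this space in the expected dimension or not at all. Weak fairness is used at exactly this point.

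\subsection{Abelian nilradicals}

When $Q$ has few orbits on $\fu$, the criterion becomes a count of roots.

\begin{corollary}[Corollary~\ref{cor:abelian}]
Suppose that $\fg$ is simple and simply laced, that $\fk$ contains a Cartan subalgebra of $\fg$, and that $\fu$ is abelian. Let $\lambda$ be weakly fair and integral. Then $\Aq(\lambda)\ne0$ if and only if $\fu\cap\fp$ has $|\Pi_\lambda|$ mutually orthogonal roots.
\end{corollary}

\subsection*{Organization of the paper}
Section~\ref{sec:reduction} reduces the problem to the evaluation of a Joseph polynomial. Its ingredients are known, and we indicate their sources as we go. Section~\ref{sec:positivity} proves the positivity theorem. Section~\ref{sec:criterion} deduces the criterion and works out an example. Section~\ref{sec:abelian} treats abelian nilradicals.

\section{From derived functor modules to orbital varieties}\label{sec:reduction}

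\subsection{Setup and notation}

\begin{blank}
Let $G_\R$ be a connected semisimple Lie group with finite center and Cartan involution $\theta$. (For a connected reductive group, the center only contributes a central character.) Let $K$ be the complexification of $G_\R^\theta$, and let $G$ be the adjoint group of $\fg$.

Let $\fq=\fl\oplus\fu$ be a $\theta$-stable parabolic subalgebra, with $\fl=\fq\cap\bar\fq$. Write $Q$ and $L$ for the corresponding subgroups of $G$, and $Q_K$ for the preimage of $Q$ in $K$. We regard $X=G/Q$ as the variety of conjugates of $\fq$, and denote the nilradical of $\fq'\in X$ by $\fu'$. Put $n=\dim X=\dim\fu$.

Fix any Cartan subalgebra $\fh$ of $\fl$, with maximal torus $T$, root system $\Delta$ and Weyl group $W$. Fix a positive system $\Delta^+=\Delta^+(\fl)\cup\Delta(\fu)$, with nilpotent algebra $\fn$ and half-sums $\rho=\rho(\fl)+\rho(\fu)$. Let $\s{\ ,\ }$ be a $W$-invariant bilinear form on $\fh^*$ such that $\s{\alpha,\alpha}$ is a positive even integer for every root $\alpha$. For $\xi\in\fh^*$, define $H_\xi\in\fh$ by $\nu(H_\xi)=\s{\nu,\xi}$.
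\end{blank}

\begin{blank}
Let $\lambda\in\fh^*$ be the differential of a unitary character of $N_{G_\R}(\fq)$, and define $\Aq(\lambda)$ as in \cite[(5.6)]{KV}. Set
\[
\zeta=\lambda+\rho(\fu),\qquad \Lambda=\lambda+\rho=\zeta+\rho(\fl).
\]
The weight $\zeta$ is orthogonal to $\Delta(\fl)$. We call $\lambda$ \emph{weakly fair} if $\operatorname{Re}\s{\zeta,\alpha}\ge0$ for all $\alpha\in\Delta(\fu)$, and \emph{integral} if $\s{\lambda,\alpha^\vee}\in\Z$ for all $\alpha\in\Delta$.

Let $\fg_0$ be the centralizer of $H_\Lambda$ in $\fg$. Its roots are those orthogonal to $\Lambda$, and none of them is a root of $\fl$. Hence
\[
\fb_0=\fq\cap\fg_0=\fh\oplus\fu_0,\qquad \fu_0=\fu\cap\fg_0,
\]
is a Borel subalgebra of $\fg_0$. Its simple roots form the set $\Pi_\lambda$, and $s_\lambda=\sum_{\gamma\in\Pi_\lambda}X_\gamma$ is a regular nilpotent element of $\fg_0$. So $\fb_0$ is the only Borel subalgebra of $\fg_0$ containing $s_\lambda$, and the orbit of $s_\lambda$ under the corresponding connected group $B_0\subset Q$ is open in $\fu_0$. If $\Lambda$ is regular, then $s_\lambda=0$.
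\end{blank}

\begin{blank}\label{blank:orbital}
Let $\cB$ be the flag variety of $\fg$. Let $\Orb=G\cdot x$ be a nilpotent orbit, and let $\cB_x$ be the variety of Borel subalgebras containing $x$. We use the following results of Spaltenstein and Steinberg; see \cite[Section~3.3]{CG}. The variety $\Orb\cap\fn$ has pure dimension $\frac12\dim\Orb$, and $\cB_x$ has pure dimension $\dim\cB-\frac12\dim\Orb$.

The irreducible components of $\Orb\cap\fn$ are the \emph{orbital varieties}. They correspond to the $G_x$-orbits of components of $\cB_x$, by comparing preimages under the maps $g\mapsto\Ad(g)^{-1}x$ and $g\mapsto \Ad(g)(\fh\oplus\fn)$ on $G$.
\end{blank}

\subsection{The orbital variety attached to \texorpdfstring{$\fq$}{q}}

The orbit $Z=K\cdot\fq$ is closed in $X$. Its conormal bundle
\[
Y=K\times_{Q_K}(\fu\cap\fp)
\]
is smooth and irreducible of dimension $n$. The moment map $\mu\colon Y\to\fp$ is proper. By Kostant and Rallis \cite{KR}, its image is the closure of one orbit $K\cdot x$, and the orbit $\Orb_\fq=G\cdot x$ has dimension $2\dim K\cdot x$. Put
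\[
d=n-\tfrac12\dim\Orb_\fq,\qquad F=\mu^{-1}(x)=\{\fq'\in Z: x\in\fu'\}.
\]
The open subset $\mu^{-1}(K\cdot x)$ of $Y$ is a homogeneous bundle with fiber $F$. Therefore $F$ is smooth and projective of pure dimension $d$, and its normal bundle in $Y$ is trivial.

Let $\widehat F$ be the preimage of $F$ under $\pi\colon\cB\to X$. It is contained in $\cB_x$, and it has pure dimension
\[
r=d+\dim\cB-n=\dim\cB_x .
\]
Hence it is a union of components of $\cB_x$.

\begin{lemma}\label{lem:Vq}
The variety $V_\fq=\overline{\Ad(Q)(\fu\cap\fp)}$ is irreducible, has codimension $d$ in $\fu$, and lies in $\overline{\Orb_\fq}$. Moreover
\[
V_\fq\cap\Orb_\fq=\Ad(Q)(\fu\cap K\cdot x),
\]
and this is the orbital variety corresponding to each component of $\widehat F$.
\end{lemma}

\begin{proof}
The set $\fu\cap K\cdot x$ is nonempty and open in $\fu\cap\fp$. So $V^\circ=\Ad(Q)(\fu\cap K\cdot x)$ is irreducible and dense in $V_\fq$. For $g\in G$, the definitions give
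\[
\Ad(g)^{-1}x\in V^\circ\quad\Longleftrightarrow\quad \Ad(g)\fq\in G_x\cdot F .
\]
The identity component of $G_x$ preserves each component of $\cB_x$, and hence preserves $F$. Thus $G_x\cdot F$ is a finite union of translates of $F$. It follows that $V^\circ$ is closed in $\Orb_\fq$, of dimension
\[
d+\dim Q-\dim G_x=n-d=\tfrac12\dim\Orb_\fq .
\]
All the assertions now follow from \ref{blank:orbital}.
\end{proof}

\subsection{Non-vanishing and an Euler characteristic}

\begin{blank}\label{blank:localization}
Let $\cN$ be the normal bundle of $Z$ in $X$, and let
\[
\cL=(K\times_{Q_K}\C_{-\lambda})\otimes\det\cN .
\]
We also write $\cL$ for the pullback of this line bundle to $Y$. Let $\cM$ be the twisted $\mathcal D_X$-module obtained as the direct image of $K\times_{Q_K}\C_{-\lambda}$ under $Z\hookrightarrow X$. The order of normal derivatives defines a good filtration $(\cM_k)_{k\ge0}$, whose associated graded sheaf on $T^*X$ is the line bundle $\cL$ on $Y$.

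The duality theorem of Hecht, Mili\v ci\'c, Schmid and Wolf \cite{HMSW} identifies the groups $H^j(X,\cM)$ with the modules cohomologically induced from $(\bar\fq,-\lambda)$; for partial flag varieties see \cite{ChangDuality} and \cite[Sections~3--4]{YOshima}. Together with Vogan's vanishing theorem (\cite[Theorem~7.1]{Vogan84}, \cite[Chapters~V and~XII]{KV}), it gives the following two facts.
\begin{enumerate}[(a)]
\item $H^0(X,\cM)$ is $A_{\bar\fq}(-\lambda)$, the complex conjugate of $\Aq(\lambda)$.
\item If $\lambda$ is weakly fair, then $H^j(X,\cM)=0$ for $j>0$.
\end{enumerate}
\end{blank}

The next statement combines Chang's multiplicity formula \cite{ChangCycles} with the known description of the associated variety of $\Aq(\lambda)$, as in \cite{Kobayashi98}. We include a proof because $\Lambda$ need not be dominant.

\begin{proposition}\label{prop:euler}
Let $\lambda$ be weakly fair. Then $\Aq(\lambda)\ne0$ if and only if $\chi(F,\cL)\neq0$.
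\end{proposition}

\begin{proof}
Identify $\fg$ with $\fg^*$. For a finitely generated $S(\fg)$-module $E$ supported in $\overline{K\cdot x}$, let $m(E)$ be its length at the generic point of $\overline{K\cdot x}$. Since $\mu$ is proper and is a homogeneous bundle over $K\cdot x$, the module $H^j(Y,\cL)$ is finitely generated, and
\[
m\bigl(H^j(Y,\cL)\bigr)=\dim H^j(F,\cL).
\]

Consider the graded module $R^j=\bigoplus_k H^j(X,\cM_k)\hbar^k$ over the Rees algebra of $U(\fg)$. Writing $R^j[\hbar]$ for the kernel of $\hbar$, we have exact sequences
\[
0\to R^j/\hbar R^j\to H^j(Y,\cL)\to R^{j+1}[\hbar]\to0 .
\]
By the graded Nakayama lemma, $R^j$ is finitely generated. Also $R^0[\hbar]=0$.

For $j>0$, fact \ref{blank:localization}(b) says that $R^j$ is $\hbar$-torsion, so it is killed by a power of $\hbar$. The function $m$ extends additively to such modules, and hence $m(R^j/\hbar R^j)=m(R^j[\hbar])$. Taking the alternating sum over $j$ gives
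\[
\chi(F,\cL)=m(R^0/\hbar R^0)=m\bigl(\gr H^0(X,\cM)\bigr).
\]

Finally, $Y$ is integral and maps onto $\overline{K\cdot x}$, so $H^0(Y,\cL)$ is torsion-free over $\C[\overline{K\cdot x}]$. Its submodule $\gr H^0(X,\cM)$ therefore has $m>0$ unless it is zero. Now apply \ref{blank:localization}(a).
\end{proof}

We identify $\fh^*$ with $H^2(\cB,\C)$, so that a character $\nu$ of $T$ is the first Chern class of the homogeneous line bundle with fiber $\C_{-\nu}$. Weights orthogonal to $\Delta(\fl)$ then define classes on $X$.

\begin{lemma}\label{lem:RR}
We have $\displaystyle\chi(F,\cL)=\frac1{r!}\int_{\widehat F}\Lambda^r$.
\end{lemma}

\begin{proof}
Write the Todd class as $e^{c_1/2}\widehat A$. The class $\widehat A$ is multiplicative and unchanged by dualizing a bundle. Since $F$ has trivial normal bundle in $Y$, its tangent bundle has the same characteristic classes as $(TZ\oplus\cN^*)|_F$. So on $F$ we have $\widehat A(TF)=\widehat A(TX)$ and
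\[
c_1(\cL)+\tfrac12c_1(TF)=\lambda+\tfrac12c_1(TZ)+\tfrac12c_1(\cN)=\lambda+\tfrac12c_1(TX)=\zeta .
\]
The Riemann--Roch theorem gives $\chi(F,\cL)=\int_F e^\zeta\widehat A(TX)$.

The class $\widehat A(T\cB)$ is a $W$-invariant power series in the roots with constant term $1$, so it equals $1$. Thus the relative tangent bundle of $\pi$ has Todd class $e^{\rho(\fl)}\pi^*\widehat A(TX)^{-1}$. Its pushforward is $1$, because $R\pi_*\mathcal O_\cB=\mathcal O_X$. Hence $\pi_*e^{\rho(\fl)}=\widehat A(TX)$, and
\[
\chi(F,\cL)=\int_{\widehat F}e^{\zeta+\rho(\fl)}=\frac1{r!}\int_{\widehat F}\Lambda^r.\qedhere
\]
\end{proof}

\subsection{Joseph polynomials}

\begin{blank}\label{blank:multidegree}
Let $E$ be a finite-dimensional representation of a torus, and let $V\subset E$ be a stable closed irreducible subvariety of codimension $c$. Its equivariant fundamental class $[V]_E$ is a homogeneous polynomial of degree $c$ on the Lie algebra of the torus. We normalize it so that the class of a linear subspace is the product of the weights of the quotient. Degenerating $V$ to a monomial scheme shows that $[V]_E$ is a nonempty sum of products of $c$ weights of $E$; see \cite[Chapter~8]{MS}.
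\end{blank}

\begin{definition}
Let $V$ be the closure of an orbital variety. Its \emph{Joseph polynomial} is $[V]_\fn\in\C[\fh]$.
\end{definition}

If $V\subset\fu$, then $[V]_\fn=[V]_\fu\prod_{\alpha\in\Delta^+(\fl)}\alpha$. In particular
\begin{equation}\label{eq:n-and-u}
[V]_\fn(H_\Lambda)=[V]_\fu(H_\Lambda)\prod_{\alpha\in\Delta^+(\fl)}\s{\rho(\fl),\alpha},
\end{equation}
and the product on the right is positive.

\begin{theorem}[{\cite{Joseph84,Hotta,Joseph89}; see \cite[Section~7.4]{CG}}]\label{thm:hotta}
Let $C$ be a component of $\cB_x$, of dimension $r$, and let $V$ be the closure of the corresponding orbital variety. There is a constant $c\ne0$ such that
\[
\int_C\xi^r=c\,[V]_\fn(H_\xi)\qquad\text{for all }\xi\in\fh^*.
\]
\end{theorem}

Both sides realize the Springer representation of the orbit in degree $r$, where it has multiplicity one. For this reason the statement holds for any choice of the invariant form.

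\begin{proposition}\label{prop:reduction}
Let $\lambda$ be weakly fair. Then $\Aq(\lambda)\ne0$ if and only if $[V_\fq]_\fu(H_\Lambda)\ne0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Vq}, the components of $\widehat F$ are translates of one another under $G$, so they have the same homology class in $\cB$. By Lemma~\ref{lem:RR}, Theorem~\ref{thm:hotta} and \eqref{eq:n-and-u}, the number $\chi(F,\cL)$ is a nonzero multiple of $[V_\fq]_\fu(H_\Lambda)$. Apply Proposition~\ref{prop:euler}.
\end{proof}

\section{Joseph polynomials at weakly fair weights}\label{sec:positivity}

The real form plays no role in this section. We abbreviate $s=s_\lambda$ and $H=H_\Lambda$.

\subsection{A vanishing condition}

\begin{lemma}\label{lem:vanishing}
Let $V\subset\fu$ be a $T$-stable closed irreducible subvariety. If $s\notin V$, then $[V]_\fu(H)=0$.
\end{lemma}

\begin{proof}
Let $T_\lambda\subset T$ be the identity component of the common kernel of the roots in $\Pi_\lambda$. It fixes $s$, and its Lie algebra contains $H$. Restriction to any fixed point of $\fu$ is inverse to the isomorphism $H^*_{T_\lambda}(\mathrm{pt})\to H^*_{T_\lambda}(\fu)$. The class of $V$ restricts to zero at a point outside $V$. Hence $[V]_\fu$ vanishes on the Lie algebra of $T_\lambda$.
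\end{proof}

\subsection{A rigidity property of \texorpdfstring{$\fq$}{q}}

\begin{blank}
For the rest of this section, $\lambda$ is weakly fair and integral. The eigenvalues of $\ad H$ are then integers, so $H$ defines a cocharacter $h\colon\C^\times\to T$. Let $\fg_+$ be the sum of the eigenspaces with positive eigenvalue, and let $N_+=\exp\fg_+$. Thus $\fu_+=\fu\cap\fg_+$. Set
\[
E_\lambda=s+\fu_+\subset\fu .
\]
The cocharacter $h$ fixes $s$ and preserves $E_\lambda$. It contracts $E_\lambda$ to $s$ as $z\to0$.
\end{blank}

The comparison of lengths in the next proof is the one that underlies Vogan's treatment of the weakly fair range in \cite{Vogan84}. Here we apply it to the fixed points of $h$ on $X$.

\begin{lemma}\label{lem:rigid}
If $\fq'\in N_+\cdot\fq$ and $s\in\fu'$, then $\fq'=\fq$.
\end{lemma}

\begin{proof}
Write $\fq'=\Ad(u)\fq$ with $u\in N_+$, and suppose that $\fq'\ne\fq$. Since $X$ is projective, we may form
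\[
\fq''=\lim_{z\to\infty}\Ad(h(z))\fq'.
\]
This point is fixed by $h$, so $H\in\fq''$. Since $h$ fixes $s$, we also have $s\in\fu''$.

We first locate $\fq''$. The intersection $\fq''\cap\fg_0$ is a parabolic subalgebra of $\fg_0$ whose nilradical contains $s$. Every Borel subalgebra of $\fg_0$ inside it contains $s$, and so equals $\fb_0$. Hence $\fq''\cap\fg_0=\fb_0$. In particular $\fh\subset\fq''$, so $\fq''=w\fq$ for some $w\in W$. Moreover no root in $w\Delta(\fl)$ is a root of $\fg_0$. This means that $w^{-1}\Lambda$ is regular for $\fl$.

Decompose
\[
w^{-1}\Lambda=\zeta'+\eta,
\]
with $\zeta'$ orthogonal to $\Delta(\fl)$ and $\eta$ in the real span of $\Delta(\fl)$. The weight $\eta$ is regular and integral for $\fl$. Under the Weyl group of $\fl$ it is therefore conjugate to the sum of $\rho(\fl)$ and a dominant weight, so $|\eta|\ge|\rho(\fl)|$. Since $|w^{-1}\Lambda|=|\Lambda|$, we obtain
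\begin{equation}\label{eq:norm}
|\zeta'|\le|\zeta| .
\end{equation}

Next let $\chi$ be a dominant character of $Q$, and let $v_\chi$ be a highest weight vector in the irreducible representation with highest weight $\chi$. Consider the equivariant morphism $\Ad(g)\fq\mapsto\C\,gv_\chi$ from $X$ to projective space. It sends $\fq''$ to the line through the component of $uv_\chi$ with the largest $H$-eigenvalue. That line has weight $w\chi$, so the eigenvalue is $\s{w\chi,\Lambda}=\s{\chi,\zeta'}$. On the other hand, $uv_\chi-v_\chi$ is a sum of eigenvectors with eigenvalues greater than $\s{\chi,\Lambda}=\s{\chi,\zeta}$. Consequently
\begin{equation}\label{eq:flow}
\s{\chi,\zeta'}\ge\s{\chi,\zeta},
\end{equation}
with equality only if $uv_\chi=v_\chi$. For $\chi=2\rho(\fu)$ the stabilizer of $\C v_\chi$ is $Q$, and $u\notin Q$, so the inequality is strict. Thus $\zeta'\ne\zeta$.

By weak fairness, $\zeta$ is a nonnegative real combination of dominant characters of $Q$. So \eqref{eq:flow} gives $\s{\zeta,\zeta'}\ge|\zeta|^2$. Together with \eqref{eq:norm}, this yields
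\[
|\zeta-\zeta'|^2=|\zeta|^2-2\s{\zeta,\zeta'}+|\zeta'|^2\le0,
\]
a contradiction.
\end{proof}

\subsection{Intersections with nilpotent orbits}

\begin{proposition}\label{prop:codim}
For every nilpotent orbit $\Orb$ of $\fg$, each component of $\Orb\cap E_\lambda$ has codimension at least $n-\frac12\dim\Orb$ in $E_\lambda$.
\end{proposition}

\begin{proof}
The group $B'=B_0N_+$ is a Borel subgroup of $G$, and the nilradical of its Lie algebra is $\fn'=\fu_0\oplus\fg_+$. Since $B_0\subset Q$, we have $B'\cdot\fq=N_+\cdot\fq$. The conormal bundle of this orbit is
\[
\{(\fq',y):\fq'\in N_+\cdot\fq,\ y\in\fu'\cap\fn'\}.
\]
It is irreducible of dimension $n$, and its fiber over $\fq$ is $\fu_0\oplus\fu_+$. Let $\Sigma$ be the open subset on which the image of $y$ in $\fn'/\fg_+=\fu_0$ belongs to $B_0\cdot s$.

The group $N_+$ acts trivially on $\fn'/\fg_+$, and $B_0$ fixes $\fq$. So $B'$ acts transitively on $(N_+\cdot\fq)\times(B_0\cdot s)$. The variety $\Sigma$ is a homogeneous bundle over this product, with fiber $E_\lambda$ over $(\fq,s)$.

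We claim that the $B'$-equivariant map
\[
p\colon\Sigma\to\fn',\qquad(\fq',y)\mapsto y,
\]
has finite fibers. By semicontinuity of fiber dimension, the points of $\Sigma$ that are not isolated in their fiber form a closed subset, and this subset is $B'$-stable. If it is nonempty, then it meets $\{\fq\}\times E_\lambda$. Letting $h(z)$ act with $z\to0$, we see that it contains $(\fq,s)$. But $p^{-1}(s)$ is a single point by Lemma~\ref{lem:rigid}. This proves the claim.

By the claim and \ref{blank:orbital},
\[
\dim p^{-1}(\Orb)\le\dim(\Orb\cap\fn')=\tfrac12\dim\Orb .
\]
The set $p^{-1}(\Orb)$ is $B'$-stable, so its codimension in $\Sigma$ equals the codimension of $\Orb\cap E_\lambda$ in the fiber $E_\lambda$.
\end{proof}

\subsection{Positivity}

\begin{theorem}\label{thm:positivity}
Let $\lambda$ be weakly fair and integral. Let $V\subset\fu$ be the closure of an orbital variety for a nilpotent orbit $\Orb$.
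\begin{enumerate}[(a)]
\item If $s\notin V$, then $[V]_\fu(H)=0$.
\item If $s\in V$, then $[V]_\fu(H)>0$, and $V\cap\Orb$ meets $E_\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is Lemma~\ref{lem:vanishing}. Suppose that $s\in V$, and let $c=n-\frac12\dim\Orb$ be the codimension of $V$ in $\fu$. Let $C_1,\dots,C_k$ be the irreducible components of $V\cap E_\lambda$. There is at least one, and each is stable under $h$.

Since $\fu$ is smooth, each $C_i$ has codimension at most $c$ in $E_\lambda$. On the other hand, $V$ lies in the union of $\Orb$ and finitely many orbits of smaller dimension. By Proposition~\ref{prop:codim}, the orbit $\Orb$ meets $E_\lambda$ in codimension at least $c$, and the smaller orbits meet it in codimension greater than $c$. Hence each $C_i$ has codimension exactly $c$ and meets $\Orb$.

The intersection of $V$ with $E_\lambda$ is therefore proper. So in $\C^\times$-equivariant cohomology, the class of $V$ restricts to
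\[
\sum_{i=1}^k m_i[C_i]_{E_\lambda},
\]
with intersection multiplicities $m_i\geq1$ \cite[Proposition~7.1]{Fulton}. The restriction map is the identity of $H^*_{\C^\times}(\mathrm{pt})$. With $s$ as origin, $E_\lambda$ is the representation $\fu_+$ of $\C^\times$, all of whose weights are positive. By \ref{blank:multidegree}, we conclude that
\[
[V]_\fu(H)=\sum_{i=1}^k m_i[C_i]_{E_\lambda}(H)>0.\qedhere
\]
\end{proof}

\section{The non-vanishing criterion}\label{sec:criterion}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $G_\R$ be a connected semisimple Lie group with finite center, let $\fq=\fl\oplus\fu$ be a $\theta$-stable parabolic subalgebra, and let $\lambda$ be weakly fair and integral. The following conditions are equivalent:
\begin{enumerate}[(1)]
\item $\Aq(\lambda)\neq0$;
\item $s_\lambda$ lies in the closure $V_\fq$ of $\Ad(Q)(\fu\cap\fp)$;
\item some element of $s_\lambda+\fu_+$ is $Q$-conjugate to an element of $\fu\cap\fp$.
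\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds for every weakly fair $\lambda$, integral or not.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:reduction}, condition (1) is equivalent to $[V_\fq]_\fu(H_\Lambda)\neq0$. So (1) implies (2) by Lemma~\ref{lem:vanishing}. Neither result uses integrality.

Assume (2). By Lemma~\ref{lem:Vq}, we may apply Theorem~\ref{thm:positivity}(b) to $V_\fq$. This gives (1). It also shows that $s_\lambda+\fu_+$ meets $V_\fq\cap\Orb_\fq$, which lies in $\Ad(Q)(\fu\cap\fp)$ by Lemma~\ref{lem:Vq}. This gives (3).

Finally, (3) implies (2), because $V_\fq$ is closed and $T$-stable and $h$ contracts $s_\lambda+\fu_+$ to $s_\lambda$.
\end{proof}

\begin{remark}
Suppose that $G_\R$ is linear and has a compact Cartan subgroup. We may take $\fh\subset\fk$. Then $\lambda$ is the differential of a character of a maximal torus in a complexification of $G_\R$, so it is integral.

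The theorem also holds for every weakly fair parameter of the metaplectic group $Mp(2k,\R)$. Indeed, after rescaling the form, the proof only needs $\Lambda$ to be rational, and integral on the coroots of the roots in $W\Delta(\fl)$. A genuine $\lambda$ has coordinates in $\frac12+\Z$. This forces all roots of $\fl$ to be short, and $\Lambda$ is integral on the coroots of short roots.
\end{remark}

\subsection{First consequences}

\begin{corollary}\label{cor:tests}
Let $\lambda$ and $\lambda'$ be weakly fair and integral.
\begin{enumerate}[(a)]
\item If $\fh\subset\fk$ and every root in $\Pi_\lambda$ is noncompact, then $\Aq(\lambda)\ne0$.
\item If $s_\lambda\notin\overline{\Orb_\fq}$, then $\Aq(\lambda)=0$.
\item If $\Aq(\lambda)\ne0$ and $s_{\lambda'}\in\overline{\Ad(Q)s_\lambda}$, then $\Aq(\lambda')\neq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a) we have $s_\lambda\in\fu\cap\fp$. Parts (b) and (c) hold because $V_\fq$ is a closed $Q$-stable subset of $\overline{\Orb_\fq}$.
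\end{proof}

In (a), any positive system for $\fl$ may be used.

\begin{remark}
Let $\fq$ be a Borel subalgebra and $\fh\subset\fk$. Then $\Lambda$ is dominant, so $\Pi_\lambda$ consists of simple roots. The group $Q$ acts on the simple root coordinates of $\fu$ by scaling, so the coordinates of the compact simple roots vanish on $V_\fq$. With Corollary~\ref{cor:tests}(a), this recovers the criterion for limits of discrete series recalled in the introduction.
\end{remark}

\subsection{Example: \texorpdfstring{$SU(6,1)$}{SU(6,1)}}

This example falls under Trapa's results \cite{Trapa01}. We include it to show how conditions (2) and (3) are used, and why conjugation by $Q$ is needed.

Let the Hermitian form have signs $(+,+,+,-,+,+,+)$, and let $\fq$ be block upper triangular with blocks of sizes $3,1,3$. Then $\fu\cap\fp$ is spanned by the matrix units $E_{i4}$ and $E_{4j}$ with $i<4<j$. So every element of $V_\fq$ has rank at most $2$. Modulo $(1,\dots,1)$, the weakly fair parameters are
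\[
\Lambda=(a+1,\,a,\,a-1;\ b;\ 1,\,0,\,-1),\qquad a,b\in\Z,\quad a\ge b\ge0 .
\]
If $a\le1$, then $s_\lambda$ has rank at least $3$, so $\Aq(\lambda)=0$. If $a\ge3$, or if $(a,b)=(2,1)$, then $\Pi_\lambda$ consists of noncompact roots, so $\Aq(\lambda)\neq0$.

For $(a,b)=(2,2)$ we have $s_\lambda=E_{24}+E_{35}$, which is not in $\fp$. However,
\[
\Ad(1+E_{34})(E_{24}+E_{45})=s_\lambda+E_{45}\in s_\lambda+\fu_+ .
\]
For $(a,b)=(2,0)$ we have $s_\lambda=E_{35}+E_{46}$, and
\[
\Ad(1-E_{45})(E_{34}+E_{46})=s_\lambda+E_{34}\in s_\lambda+\fu_+ .
\]
We conclude that $\Aq(\lambda)\ne0$ if and only if $a\ge2$.

\section{Parabolic subalgebras with abelian nilradical}\label{sec:abelian}

\subsection{A count of singular roots}

Suppose that $\fg$ is simple and that $\fu$ is nonzero and abelian. Then $Q$ acts on $\fu$ through $L$. By Richardson, R\"ohrle and Steinberg \cite{RRS}, the orbits form a chain $\fu(0),\fu(1),\dots,\fu(\ell)$ for the closure order. Here $\ell$ is the largest number of mutually orthogonal long roots in $\Delta(\fu)$, and a sum of nonzero root vectors for any $k$ such roots lies in $\fu(k)$.

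\begin{corollary}\label{cor:abelian}
Suppose in addition that $\fg$ is simply laced and that $\fh\subset\fk$. Let $m$ be the largest number of mutually orthogonal roots in $\Delta(\fu\cap\fp)$, and let $\lambda$ be weakly fair and integral. Then $\Pi_\lambda$ is the set of all positive roots orthogonal to $\lambda+\rho$, and
\[
\Aq(\lambda)\neq0\quad\Longleftrightarrow\quad|\Pi_\lambda|\le m .
\]
\end{corollary}

\begin{proof}
Take two distinct roots of $\fu_0$. Their sum is not a root, since $\fu$ is abelian. If their difference were a root, it would be a root of both $\fl$ and $\fg_0$, which is impossible. So the roots of $\fu_0$ are mutually orthogonal. Hence they all belong to $\Pi_\lambda$, and $s_\lambda\in\fu(|\Pi_\lambda|)$.

Let $\tau$ be the involution of $\fg$ equal to $1$ on $\fl$ and to $-1$ on $\fu\oplus\bar\fu$. The fixed algebra of $\tau\theta$ is reductive, and $\fu\cap\fp$ is the abelian nilradical of one of its parabolic subalgebras, with Levi factor $\fl\cap\fk$. Apply \cite{RRS} to its simple factors. We find that the dense orbit of the Levi subgroup on $\fu\cap\fp$ contains a sum of root vectors for $k$ mutually orthogonal roots, for some $k\le m$. Hence $V_\fq=\overline{\fu(k)}$. Since $\fu\cap\fp$ meets $\fu(m)$, we have $k=m$. Now apply Theorem~\ref{thm:main}.
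\end{proof}

\subsection{Examples}

\begin{example}
Let $G_\R=SO^*(2p+2q)$ with $p+q\geq 3$, and let the real Levi subgroup be $U(p,q)$. Then $\fu=\Lambda^2\C^{p+q}$ and $\fu\cap\fp=\Lambda^2\C^p\oplus\Lambda^2\C^q$. A weakly fair $\Aq(\lambda)$ is therefore nonzero if and only if the number of pairs $i<j$ with $\Lambda_i+\Lambda_j=0$ is at most $\lfloor p/2\rfloor+\lfloor q/2\rfloor$.
\end{example}

\begin{example}
Let $G_\R$ be a linear group of type $E_{7(-5)}$, and let the real Levi subalgebra be $\mathfrak e_{6(2)}\oplus\mathfrak u(1)$. Then $\fu\cap\fp$ is the space of $2\times6$ matrices, so $m=2$. Write $\lambda=-k\varpi$, where $\varpi$ is the minuscule weight. This parameter is weakly fair for $k\le9$. The set $\Pi_\lambda$ consists of the roots of $\fu$ of height $k$. There are at most two of these for $k\le8$, and three for $k=9$. So the only weakly fair module that vanishes is $\Aq(-9\varpi)$.
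\end{example}

\begin{example}
The same method applies when $\fg$ is not simply laced. Let $G_\R=Sp(p,q)$, with real Levi subgroup $U(p,q)$. Then $\fu=S^2\C^{p+q}$ and $\fu\cap\fp=\C^p\otimes\C^q$, so $V_\fq$ is the variety of symmetric matrices of rank at most $2\min(p,q)$. Write $\Lambda=(a,a-1,\dots,-b)$, where $a+b+1=p+q$. Weak fairness means $a\ge b$. The matrix $s_\lambda$ is zero if $b<0$, and has rank $2b+1$ otherwise. By Theorem~\ref{thm:main},
\[
\Aq(\lambda)\ne0\quad\Longleftrightarrow\quad b<\min(p,q).
\]
\end{example}

\end{document}
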